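\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[top=30mm,bottom=30mm,left=28mm,right=28mm]{geometry}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\bs}{\boldsymbol}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ja}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Stability for all times without external parameters]{Stability for All Times of Typical Small Solutions to Nonlinear Schr\"odinger Equations without External Parameters}
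\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider nonlinear Schr\"odinger equations on the circle with a nonzero cubic term and no external parameter. For Gaussian initial data of size $\eps$, we prove that with probability at least $1-\eps^{1/2}$ the solution lies on a full dimensional invariant torus, and each of its actions is almost conserved for all times. The data may be Gevrey, or only of high Sobolev regularity. In particular, there are full dimensional invariant tori whose actions decay like a power. The proof is a KAM iteration in norms that are adapted to the resonances met along the way.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
For how long does a small solution of a Hamiltonian partial differential equation keep its actions? When external parameters make the linear frequencies non-resonant, Birkhoff normal form gives polynomially long times in Sobolev spaces \cite{BG06} and sub-exponentially long times in analytic spaces \cite{FG13}. This paper deals with the equation
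\begin{equation}\label{nls}
\ii u_t=-u_{xx}+\varphi(|u|^2)u,\qquad x\in\T=\R/2\pi\Z,
\end{equation}
where $\varphi$ is real analytic near $0$, $\varphi(0)=0$ and $\varphi'(0)\ne0$. It has no external parameter, and its linear frequencies are integers.

Kuksin and P\"oschel \cite{KP96} used the amplitudes as inner parameters to construct finite dimensional tori for such equations. For most data of size $\eps$ in high Sobolev spaces, stability over times $\eps^{-r}$ is due to Bourgain \cite{B00} and to Bernier, Faou and Gr\'ebert \cite{BFG20}. Liu and Xiang \cite{LX} extended rational normal form to Gevrey spaces. They reached the time $\eps^{-|\ln\eps|^\beta}$, for any $\beta<1$, outside a set of Gaussian measure $\eps^{1/8}$. For the Schr\"odinger--Poisson equation, Bernier, Camps, Gr\'ebert and Wang \cite{BCGW} reached $\exp(c|\ln\eps|^2/\ln|\ln\eps|)$.

Infinite times call for infinite dimensional KAM tori. With infinitely many external parameters these were built by P\"oschel \cite{P02} and, with Gevrey decay, by Bourgain \cite{B05}. Cong \cite{C24} lowered the decay of the actions to $e^{-c\ln^\sigma|a|}$, $\sigma>2$. Biasco, Corsi, Gentile and Procesi \cite{BCGP} proved that, for most convolution potentials, most small Gevrey data lie on such tori. The persistence of full dimensional tori with power decay is a problem of Kuksin \cite[Problem 7.1]{K04}. Sobolev tori based on sparse sets of modes were found in \cite{BMP23}, and Tong and Li \cite{TL} showed that a Diophantine condition of Bourgain's type does not by itself ensure persistence at power decay. Without external parameters, Bernier, Gr\'ebert and Robert \cite{BGR} constructed infinite dimensional tori on lacunary sets of modes, and Bernier and Procesi \cite{BP} recently constructed full dimensional ones. The tori of \cite{BP} are labelled by super-exponentially decreasing sequences. That paper explains that its method does not reach typical data, and it lists stability for all times of typical solutions of \eqref{nls} as open.

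We prove this stability, both in Gevrey spaces and in high Sobolev spaces; see Theorem \ref{main}. Let us describe informally the two main difficulties.

The first is the size of inner parameters. A divisor $\ell\cdot\omega$ can be moved only by about the largest action in the support of $\ell$, and this action may be extremely small. We expand the Hamiltonian as $\sum_\ell z^\ell f_\ell(I)$ and localize the actions $I$ in balls of radius $r_j\to0$. The perturbation must shrink like $r_j^2$. A mode whose action is smaller than $r_j$ provides no randomness, but its radius in the norm can still be decreased. We let this radius shrink first like $r_j^{1/2}$ and later like $r_j^{1/3}$. A monomial with four factors of the first kind, or six factors of either kind, then shrinks fast enough without being eliminated. Every other divisor is either large or involves a mode that does provide randomness.

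The second difficulty is specific to power decay. The number of integer vectors $k$ with $\sum|k_a|\ln(3\ja a)\le L$ is exponential in $L$. A scheme that prepares for the worst divisor at each step therefore loses a fixed amount of analyticity at each step. We do not exclude all resonances. If $k$ is resonant at step $j$, we keep the corresponding terms and lower the weight of $k$ in the norm by the factor $r_j$. To keep an algebra, the weights of all sums containing $k$ must be lowered too. The accumulated loss is described by forests of nested resonances, and the key fact is that with high probability
\[
\text{total loss of a forest}\ \le\ C\sum_{\text{leaves}}\ln(3\ja a),
\]
where $C$ does not depend on the number of steps involved.

Several ingredients come from earlier work. The twist is that of \cite{KP96}. Localizing in the actions is Arnold's method \cite{A63}, and counting divisors along trees goes back to Siegel and Eliasson \cite{S42,E96}. A preliminary regularizing normal form is used in \cite{BGR}; we build ours by a variant of Treschev's continuous averaging \cite{Tr}. The insight that the amplitude-frequency map of \eqref{nls} can be inverted, up to terms cancelled by gauge invariance, through the boundedness of an operator of Hilbert type is due to \cite{BP}. Condition \eqref{tn} and Lemma \ref{hilbert} play that role here. Transport of Gaussian measures through Liouville's theorem is as in \cite{Tz}. All the statements that we need are proved below.

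The paper is organized as follows.

Section \ref{s2} states two propositions on forests and the main theorem. The propositions are proved in Section \ref{s3}.

Section \ref{s4} gives a convergent resonant normal form for the Galerkin truncations of \eqref{nls}. Section \ref{s5} contains the KAM iteration, and Section \ref{s6} estimates the measure of the actions for which it never stops.

Section \ref{s7} returns to the initial data and removes the truncation. Two elementary lemmas are in the Appendix.

\section{Notations and main results}\label{s2}
We identify $u$ with its Fourier coefficients $(u_a)_{a\in\Z}$ and put $\ja a=(1+a^2)^{1/2}$. For sequences, $|\cdot|_1$ is the sum of the moduli and $|\cdot|$ is the Euclidean norm. The Wiener algebra is $\mc W=\{u:|u|_1<\infty\}$; small solutions of \eqref{nls} are unique in $C(\R;\mc W)$. Integer vectors $k,l,\ell$ are finitely supported, and $e_a$ is the standard basis. The \emph{mass}, \emph{momentum} and \emph{energy} of $\ell$ are
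\[
\sum_a\ell_a,\qquad \sum_aa\ell_a,\qquad E(\ell)=\sum_aa^2\ell_a .
\]
We call $\ell$ \emph{balanced} if its mass and momentum vanish. In any complex coordinates $z$ we write
\[
I_a=|z_a|^2,\quad z^\ell=\prod_az_a^{\ell_a^+}\bar z_a^{\ell_a^-},\quad
\{f,g\}=-\ii\sum_a(\partial_{z_a}f\,\partial_{\bar z_a}g-\partial_{\bar z_a}f\,\partial_{z_a}g).
\]
Thus $\dot f=\{f,g\}$ along the flow of $g$, and $\{\omega\cdot I,z^\ell\}=\ii(\ell\cdot\omega)z^\ell$.

\subsection{Forests of resonances}
Let $L_j=1.01^jL_0$ with $L_0>0$. For each $j\ge0$ let $\mc R_j$ be a set of nonzero integer vectors.

\begin{definition}
A \emph{forest} $T$ consists of finitely many \emph{leaves} and \emph{clusters}. Each leaf carries a vector $ce_a$ with $c\in\Z\setminus\{0\}$, and $a$ is its \emph{mode}. A cluster $v$ is a set of leaves together with a \emph{level} $j(v)\ge0$. We require that:
\begin{enumerate}[(1)]
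\item the sum $k_v$ of the vectors carried by the leaves of $v$ belongs to $\mc R_{j(v)}$;
\item if two distinct clusters share a leaf, then their levels differ, and the one of lower level is contained in the other.
\end{enumerate}
The \emph{size} of a set of leaves is the sum of $\ln(3\ja a)$ over its leaves. We write $|T|$ and $|v|$ for the sizes of $T$ and $v$. The \emph{loss} of $T$ is $L(T)=\sum_vL_{j(v)}$.
\end{definition}

\begin{definition}
A forest is \emph{separated} if every cluster has a leaf whose mode is the mode of no other leaf of the forest. Vectors $k_1,\dots,k_d$ are \emph{separated} if each of them has a nonzero coordinate at which all the others vanish.
\end{definition}

In a separated forest, the vectors $k_v$ of any given level are separated. The first proposition reduces all forests to separated ones.

\begin{proposition}\label{p1}
If $L(T)\le A|T|$ for every separated forest, then $L(T)\le12A|T|$ for every forest.
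\end{proposition}

The second one treats random sets of resonances.

\begin{proposition}\label{p2}
Let the sets $\mc R_j\subset\{k:|k|_1\le L_j^2\}$ be random and adapted to a filtration $(\mathscr A_j)$, with $\mc R_0=\emptyset$. Let $\nu>0$. Assume that for all $j,d\ge1$ and all separated $k_1,\dots,k_d$,
\begin{equation}\label{joint}
\begin{aligned}
\PP(k_1,\dots,k_d\in\mc R_j\mid\mathscr A_{j-1})&\le e^{-dL_j/1000},\\
\PP(k_1,\dots,k_d\in\mc R_j)&\le\nu e^{-dL_j/1000}.
\end{aligned}
\end{equation}
If $L_0$ exceeds an absolute constant, then with probability at least $1-2\nu e^{-L_0/4000}$ every forest satisfies $L(T)\le10^6|T|$.
\end{proposition}

\subsection{Nonlinear Schr\"odinger equation in Gevrey and Sobolev spaces}
Let $s_0=10^8$. Fix $\theta\in(0,1)$ and $\alpha,\rho,s\ge0$ such that
\begin{equation}\label{range}
\rho>0\quad\text{or}\quad s\ge s_0,
\end{equation}
and set $w(a)=\alpha|a|+\rho|a|^\theta+s\ln\ja a$. Let $g_a$ be independent complex Gaussian variables with density $\pi^{-1}e^{-|g|^2}$. We consider the initial datum
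\begin{equation}\label{data}
u(0,x)=\eps\sum_{a\in\Z}g_ae^{-w(a)}e^{\ii ax}.
\end{equation}

\begin{theorem}\label{main}
There is $\eps_0>0$, depending on $\varphi$ and $w$, such that for $0<\eps\le\eps_0$ there is a Borel set $\mc V_\eps\subset\mc W$ with the following properties. The datum \eqref{data} belongs to $\mc V_\eps$ with probability at least $1-\eps^{1/2}$. If $u(0)\in\mc V_\eps$, then the solution of \eqref{nls} is global, and:
\begin{enumerate}[(i)]
\item for all $t\in\R$ and $a\in\Z$, the actions $I_a=|u_a|^2$ satisfy
\begin{equation}\label{stab}
|I_a(t)-I_a(0)|\le\min\big\{\eps^3e^{-2w(a)},\ \eps^{1/2}I_a(0)\big\};
\end{equation}
\item there are a continuous injective map $U:\T^\Z\to\mc W$ with $U(0)=u(0)$ and a vector $\omega\in\R^\Z$ such that $t\mapsto U(\vartheta-\omega t)$ solves \eqref{nls} for every $\vartheta\in\T^\Z$. Moreover $\ell\cdot\omega\ne0$ for every balanced $\ell\neq0$.
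\end{enumerate}
\end{theorem}

Here $\T^\Z$ has the product topology, so these solutions are almost periodic.

To compare with \cite{LX}, let $\|u\|_{\rho,\theta}^2=\sum e^{2\rho|a|^\theta}|u_a|^2$ with $\rho>0$. Let $\mu$ be the probability measure used there. It lives on the ball $\|u\|_{\rho,\theta}<1$, with formal density proportional to $\exp(-\sum e^{2\rho|a|^\theta}a^2|u_a|^2)$.

\begin{corollary}\label{c1}
For small $\eps$ and for all $v$ outside a set of $\mu$-measure $C\eps^{1/2}$, the solution with $u(0)=\eps v$ satisfies, for all $t\in\R$,
\[
\|u(t)\|_{\rho,\theta}\le(1+\eps^{1/2})\eps,\qquad \sup_ae^{2\rho|a|^\theta}|I_a(t)-I_a(0)|\le\eps^3 .
\]
\end{corollary}

The proof also yields tori with an exactly prescribed rate of decay.

\begin{corollary}\label{c2}
For small $\eps$, equation \eqref{nls} has an invariant torus $U(\T^\Z)$ as in (ii) on which $\frac12\eps e^{-w(a)}\le|u_a|\le2\eps e^{-w(a)}$ for all $a$. In particular one can have $|u_a|\asymp\eps\ja a^{-s}$ for any $s\ge s_0$.
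\end{corollary}

\begin{remark}
In \cite{LX} the time is $\eps^{-|\ln\eps|^\beta}$, the exceptional measure is $\eps^{1/8}$ and the variation of the actions is $\eps^{5/2}$. Corollary \ref{c1} improves all three. The good set of \cite{LX} is open; we make no such claim for infinite times.
\end{remark}

\begin{remark}
For $\alpha=\rho=0$, the datum \eqref{data} almost surely lies in $H^{s'}$ exactly when $s'<s-\frac12$. By \eqref{stab}, all these norms stay almost constant forever. Corollary \ref{c2} answers Kuksin's question positively for \eqref{nls} and large powers. We have not optimized $s_0$, and low regularity is not covered.
\end{remark}

\section{Proof of properties of forests}\label{s3}

\subsection{Proof of Proposition \ref{p1}}
A leaf of a cluster $v$ is \emph{repeated in $v$} if another leaf of $v$ has the same mode. Call $v$ \emph{thin} if the leaves repeated in $v$ have total size at most $|v|/2$.

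1) Suppose that all clusters of $T$ are thin. We show $L(T)\le2A|T|$ by induction on the number of leaves. The maximal clusters are disjoint, so we may assume that one cluster $v$ contains all the leaves. The clusters that have a leaf not repeated in $v$ form a separated forest, so their loss is at most $A|T|$. The other clusters form a forest on the repeated leaves. This forest has thin clusters, fewer leaves, and size at most $|T|/2$. By induction its loss is at most $A|T|$.

2) For general $T$ we use induction on the number of clusters. By 1) we may assume that some cluster is not thin. Let $v$ be such a cluster of least level. The clusters of lower level inside $v$ are thin, so their loss is at most $2A|v|$.

Replace the leaves of $v$ by the leaves $(k_v)_ae_a$, one for each $a$ in the support of $k_v$. These new leaves, with a single cluster of level $j(v)$, form a separated forest. Hence $L_{j(v)}\le A|v|$. Now delete $v$ and the clusters of lower level inside it. Every remaining cluster either contained $v$ or was disjoint from it, so we obtain a forest $T'$. At least half of the size of the repeated leaves has disappeared. Thus $|T'|\le|T|-|v|/4$, and
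\[
L(T)\le L(T')+3A|v|\le12A|T'|+3A|v|\le12A|T|.\qed
\]

\subsection{Proof of Proposition \ref{p2}}
By Proposition \ref{p1}, it suffices to bound the probability that some separated forest has $L(T)>24000|T|$.

Order the leaves of such a forest so that every cluster is an interval, and encode it by a word. A leaf $ce_a$ gives the letter $(a,\,c\bmod(2a^4+1))$. A cluster $v$ of level $j$ gives an opening and a closing bracket, both marked with $j$. The opening bracket also records the numbers $(k_v)_a$ for $|a|\le L_j^{1/2}$. For $|a|>L_j^{1/2}$ we have $|(k_v)_a|\le L_j^2<a^4$, so $(k_v)_a$ is determined by the residues of the leaves. Hence the word determines all pairs $(j(v),k_v)$, as well as $L(T)$ and $|T|$.

Give a leaf letter the weight $(3\ja a)^{-6}$ and a bracket of level $j$ the weight $e^{-L_j/4000}$. For large $L_0$, the total weight of the alphabet is at most
\[
\sum_a\frac{2a^4+1}{(3\ja a)^6}+2\sum_j(2L_j^2+1)^{2L_j^{1/2}+1}e^{-L_j/4000}\le\frac12 .
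\]
So the weights of all words, defined as products, add up to at most $2$.

Fix a word that can arise in this way. Apply the first bound of \eqref{joint} to its levels in decreasing order, and the second bound to its lowest level. The probability that $k_v\in\mc R_{j(v)}$ for all $v$ is at most
\[
\nu e^{-L(T)/1000}\le\nu e^{-L_0/4000}\cdot e^{-L(T)/2000}e^{-6|T|}.
\]
The last product is the weight of the word. Summing over words ends the proof.\qed

\section{Resonant normal form and its decomposition}\label{s4}
Put $\nu=\eps^{1/2}$ and $u=\nu^{3/2}z$. The datum \eqref{data} becomes $z_a=\sigma_ag_a$, where
\[
\sigma_a^2=e^{-x_a},\qquad x_a=\ln(1/\nu)+2w(a).
\]
Let $\Lambda_a=2\ln(\ja a/\eps)$ and $b_a=(2\Lambda_a)^{1/2}\sigma_a$. By \eqref{range}, for small $\eps$,
\begin{equation}\label{basic}
x_a\ge s_0\ln(3\ja a),\qquad \sigma_a\le b_a\le\min\{e^{-0.49x_a},\ \nu^{2/5}\ja a^{1/8}e^{-w(a)}\}.
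\end{equation}

Until Subsection \ref{limit} we keep only the modes $|a|\le N$. \emph{All constants, all smallness conditions on $\eps$, and all $o(1)$ as $\eps\to0$ depend only on $\varphi$ and $w$.} We write $\PP$ for the law of $(\sigma_ag_a)_{|a|\le N}$. Its density is proportional to $e^{-\mc N}$, where $\mc N=\sum I_a/\sigma_a^2$. In the time $\nu^3t$, the truncated equation has the Hamiltonian
\[
H=\nu^{-3}H_0+\sum_{n\ge1}\nu^{3(n-1)}K_n^0,\quad H_0=\sum_aa^2I_a,\quad K_n^0=\frac{\varphi^{(n)}(0)}{(n+1)!}\int_\T|z|^{2n+2}\frac{dx}{2\pi}.
\]

\subsection{Resonant normal form}
A signed mode $\iota=(\pm,a)$ stands for $z_a$ or $\bar z_a$, and $\bar\iota=(\mp,a)$. A tuple $\bs p$ of signed modes gives a monomial $z_{\bs p}=z^\ell I^m$. We say that $\bs p$ is balanced if $\ell$ is, and we put $E(\bs p)=E(\ell)$. We consider polynomials $K=\sum c(\bs p)z_{\bs p}$, where $\bs p$ runs over the balanced tuples of length $2n+2$ and $c$ is symmetric.

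For a balanced $\bs q$ of length $2n$, put $c(a;\bs q)=c((+,a),(-,a),\bs q)$. Let $\Sigma(\bs q)$ be the sum of the moduli of the modes of $\bs q$, with the two largest omitted, and let
\[
D(\bs q)=n^2+\Sigma(\bs q)^2+|E(\bs q)|.
\]
Define $\tn K$ as the least $A$ such that $|c|\le A$ and
\begin{equation}\label{tn}
|c(a;\bs q)-c(a';\bs q)|\le\frac{A\,D(\bs q)}{\min(\ja a,\ja{a'})}\quad\text{whenever $a,a'$ are not modes of $\bs q$}.
\end{equation}
The coefficients of $K_n^0$ are constant, so $\tn{K_n^0}\le C^n$. Let $\pi K$ be the part of $K$ with $|E|\ge n^2$. Let $\mc XK$ be obtained from $\pi K$ by multiplying its coefficients by $\ii n/E$. Then $\{H_0,\mc XK\}=-n\pi K$.

\begin{lemma}\label{br1}
If $K,K'$ have degrees $2k+2$ and $2m+2$ with $k,m\ge1$, then
\[
\tn{\{K,\mc XK'\}}\le Ck\,\tn K\,\tn{\pi K'}.
\]
\end{lemma}
\begin{proof}
Let $c,c'$ be the coefficients of $K,\pi K'$, and normalize both norms to $1$. The coefficient of the bracket at $\bs p$ is an average, over the splittings $\bs p=(\bs p_1,\bs p_2)$ with $\bs p_1$ of length $2k+1$, of the terms
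\[
\pm(2k+2)(2m+2)\frac m{E''}\,c(\bs p_1,\iota)\,c'(\bar\iota,\bs p_2),\qquad E''=E(\bar\iota,\bs p_2).
\]
Here $\iota$ is the signed mode that balances $\bs p_1$. The term is absent if there is no such mode or if $|E''|<m^2$. Each term is at most $16km^2/|E''|\le16k$.

To check \eqref{tn}, take $\bs p=((+,a),(-,a),\bs q)$ and put $D=D(\bs q)$. Fix a splitting; it divides $\bs q$ into $\bs q_1$ and $\bs q_2$. We compare the terms for $a$ and $a'$, using two observations.

(A) Suppose that $c$ or $c'$ is evaluated at $(a;\bs q')$ and $(a';\bs q')$, where $a,a'$ are not modes of $\bs q'$ and $\Sigma(\bs q')\le\Sigma(\bs q)$. Then $D(\bs q')\le D+|E''|$, so $D(\bs q')m^2/|E''|\le2D$. Hence \eqref{tn} for that factor gives the required bound.

(B) If $\ja a\le3D+|E''|$, then $m^2/|E''|\le4D/\ja a$, so the term itself obeys the required bound. The same holds with $a'$.

Suppose first that $(+,a)$ and $(-,a)$ are on the same side, say in $\bs p_1$; the other case is symmetric. Then $\iota$ and $E''$ do not depend on $a$. The mode of $\iota$ is bounded by the sum of the moduli of the modes of $\bs q_2$, which gives $\Sigma(\bs q_1,\iota)\le\Sigma(\bs q)$. If the mode of $\iota$ is neither $a$ nor $a'$, use (A). Otherwise this mode occurs exactly once in $(\bar\iota,\bs q_2)$. Apply Lemma \ref{three} to that tuple, with $l$ made of $\bar\iota$ and the two largest entries of $\bs q_2$. This gives (B) for both terms.

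Suppose next that $(+,a)$ and $(-,a)$ are on different sides. If $\bs q_1$ is balanced, the product of coefficients is $c(a;\bs q_1)c'(a;\bs q_2)$, and we use (A) for each factor. If not, the vectors $\ell$ of both $(\bs p_1,\iota)$ and $(\bar\iota,\bs p_2)$ have $\ell_a\ne0$. One of these tuples contains at most one of the two largest entries of $\bs q$. Apply Lemma \ref{three} to it, with $l$ made of that entry, the entry $(\pm,a)$, and $\iota$ or $\bar\iota$. Its energy is at most $|E(\bs q)|+|E''|$ in modulus, so (B) holds. The term for $a'$ is treated in the same way.
\end{proof}

Write $\mm=\sum_aI_a$ and $Z_4=\varphi'(0)(\mm^2-\frac12\sum_aI_a^2)$. This is the part of $K_1^0$ with $E=0$.

\begin{theorem}\label{nf}
There is a symplectic map $\phi$ on $\{|z|_1<1\}$, bi-Lipschitz for $|\cdot|_1$ with constant $2$, such that
\begin{equation}\label{Ht}
\tilde H:=H\circ\phi=\nu^{-3}H_0+Z_4+\sum_{n\ge2}\nu^{3(n-1)}K_n,\qquad \tn{K_n}\le C^n,\quad\pi K_n=0 .
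\end{equation}
For every point $z$ and every compact subset $\mc K$ of the polydisc $\{|z_a|\le\frac45b_a\ \forall a\}$,
\begin{equation}\label{phimove}
\big||\phi(z)_a|-|z_a|\big|\le\nu^3\sigma_a\ja a^{-3/4},\qquad \PP(\phi(\mc K))\ge\PP(\mc K)-\nu^3 .
\end{equation}
\end{theorem}
\begin{proof}
1) \emph{Construction.} For $\tau\ge0$ solve the triangular system
\[
\dot K_n=-n\pi K_n+S_n,\qquad S_n=\sum_{k+m=n}\{K_k,\mc XK_m\},\qquad K_n(0)=K_n^0 .
\]
Take $c_*>0$ small, and then $A_0$ with $\tn{K_n^0}\le c_*A_0^n/(2n^2)$. Put $A(\tau)=A_0\exp(2-2e^{-\tau/2})$. We claim that
\[
\tn{K_n}\le c_*A^n/n^2,\qquad\tn{\pi K_n}\le c_*e^{-\tau/2}A^n/n^2 .
\]
If this holds below $n$, Lemma \ref{br1} gives $\tn{S_n}\le Cc_*^2e^{-\tau/2}A^n/n=Cc_*^2(A^n)'/n^2$. Duhamel's formula and the bound $\int_0^\tau e^{-n(\tau-\tau')-\tau'/2}d\tau'\le2e^{-\tau/2}/n$ then give the claim for $n$, provided $4Cc_*\le1$.

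So $K_n(\tau)$ has a limit $K_n$ with $\pi K_n=0$, and $K_1=Z_4$. Let $H_\tau$ be the Hamiltonian built from the $K_n(\tau)$, and let $\chi_\tau=\sum\nu^{3n}\mc XK_n(\tau)$. Then $\partial_\tau H_\tau=\{H_\tau,\chi_\tau\}$. Hence $H_\tau\circ\phi_\tau=H$, where $\phi_\tau$ is the flow of $-\chi_\tau$. On the ball $|z|_1<3$, the vector field of $\chi_\tau$ and its derivative are $O(\nu^3e^{-\tau/2})$ for $|\cdot|_1$. Thus $\phi_\infty$ exists, and $\phi=\phi_\infty^{-1}$ satisfies \eqref{Ht}.

2) \emph{A bound on monomials.} Consider a tuple $\bs p$ of $\mc XK_n$, with $z_{\bs p}=z^\ell I^m$. Mark a subtuple whose monomial is $z^\ell$. Let $a_1,a_2$ be its two largest modes, $|a_1|\ge|a_2|$, and let $a_3,\dots,a_{2n+2}$ be all the other modes of $\bs p$. There are at most $C^n$ patterns of signs and marked positions. Given the pattern and $(a_i)_{i\ge3}$, each of $a_1,a_2$ determines the other.

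Zero momentum and the inequality $(X+Y)^\theta\le X^\theta+(2^\theta-1)Y^\theta$ for $X\ge Y\ge0$ give
\[
w(a_1)\le w(a_2)+s\ln(2n+2)+\sum_{i\ge3}\big(\alpha|a_i|+(2^\theta-1)\rho|a_i|^\theta\big).
\]
With \eqref{range}, this yields $\prod_ie^{-w(a_i)}\le C^ne^{-2w(a_1)}\prod_{i\ge3}\ja{a_i}^{-10}$. Lemma \ref{three} gives $|E|^{-1}\le C^n\ja{a_1}^{-1}\prod_{i\ge3}\ja{a_i}^2$. By \eqref{basic},
\begin{equation}\label{mono}
\frac{\prod_ib_{a_i}}{|E(\bs p)|}\le C^n\nu^{3/5}\sigma_{a_1}^2\ja{a_1}^{-3/4}\prod_{i\ge3}\ja{a_i}^{-7}.
\end{equation}

3) \emph{Displacement.} Let $\mc P=\{|z_a|\le b_a\ \forall a\}$. Only tuples with $\ell_a\ne0$ contribute to $\{I_a,\chi_\tau\}$. For them $|a|\le|a_1|$, and $|z_{\bs p}|\le(|z_a|/b_a)\prod b_{a_i}$ on $\mc P$. We sum \eqref{mono} over these tuples. If $a\in\{a_1,a_2\}$, only $(a_i)_{i\ge3}$ is free. If $a=a_i$ with $i\ge3$, we also sum over $a_1$, using $\sum_{|a_1|\ge|a|}\sigma_{a_1}^2\le C\ja a^2\sigma_a^2$. We get
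\[
|\{I_a,\chi_\tau\}|\le C\nu^{18/5}e^{-\tau/2}|z_a|\sigma_a\ja a^{-3/4}\quad\text{on }\mc P.
\]
So the trajectories in question stay in $\mc P$, and the first bound of \eqref{phimove} holds.

4) \emph{Measure.} We have $\{\mc N,z_{\bs p}\}=\ii(\sum\ell_a\sigma_a^{-2})z_{\bs p}$, and the factor is at most $(2n+2)\sigma_{a_1}^{-2}$. For a fixed pattern and fixed $(a_i)_{i\ge3}$, each $\ell$ arises from at most two values of $a_1$. Monomials with different $\ell$ are orthogonal in $L^2(\mc P,\PP)$. Since $\sum\ja{a_1}^{-3/2}<\infty$, \eqref{mono} gives
\[
\|\{\mc N,\chi_\tau\}\|_{L^2(\mc P,\PP)}\le C\nu^{18/5}e^{-\tau/2}.
\]
By Liouville's theorem this bounds $|\frac d{d\tau}\PP(\phi_\tau\circ\phi(\mc K))|$. Integration in $\tau$ ends the proof.
\end{proof}

\subsection{Scales and decomposition}
We fix
\begin{equation}\label{scales}
\begin{gathered}
\delta=\tfrac1{200},\qquad\eta=10^{-5},\qquad L_j=\tfrac1{40}1.01^j\ln(1/\nu)\quad(j\ge-1),\\
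r_j=e^{-L_j},\qquad M_j=r_j^{-\eta},\qquad\gamma_j=\nu r_j^{1-\delta}.
\end{gathered}
\end{equation}
For small $\eps$, constants and powers of $L_j$ are absorbed by any fixed negative power of $r_j$, uniformly in $j$. By \eqref{basic} and $\nu=r_0^{40}$,
\begin{equation}\label{tail}
\sum_{|a|>M_j}b_a^2\le\nu r_j^2,\qquad\text{and}\qquad x_a\le20L_{j+1}\ \Longrightarrow\ |a|\le M_j^{1/40}.
\end{equation}

From now on we write functions as formal series
\begin{equation}\label{series}
f=\sum_\ell z^\ell f_\ell(y),\qquad y=(\mm,I)\in\mathbb C\times\mathbb C^{2N+1},
\end{equation}
in which $\mm$ is an independent variable. A series is evaluated at $z$ by substituting $y(z)=(\sum|z_a|^2,(|z_a|^2)_a)$. It is \emph{real} if $f_{-\ell}(\bar y)=\overline{f_\ell(y)}$, and \emph{balanced} if only balanced $\ell$ occur. Put
\[
\mm_j=\mm-\sum_{|a|\le M_j}I_a,\qquad I_{>j}=(I_a)_{|a|>M_j}.
\]

The \emph{rank} of a monomial $z^\ell I^m$ is the least $j\ge0$ with $\sum_{|a|>M_j}m_a\le2$. Let $Q_j$ be the part of rank $j$ of the last sum in \eqref{Ht}. It vanishes when $j\ge1$ and $M_{j-1}\ge N$. Let $\#(\ell,m)$ be the number of tuples with monomial $z^\ell I^m$.

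\begin{lemma}\label{dec}
$Q_j$ is represented by a real balanced series $\sum_{\ell,m,q}z^\ell I^mG_{\ell mq}$. Here $m$ is supported in $|a|\le M_j$, and $G_{\ell mq}$ is a form of degree $q\le2$ in $(\mm_j,I_{>j})$. Writing $2n+2=|\ell|_1+2|m|_1+2q$, we have $n\ge2$, $|E(\ell)|<n^2$ and
\[
|G_{\ell mq}|\le\nu^3C^n\,\#(\ell,m)\,(|\mm_j|+|I_{>j}|)^q\prod_a\ja a^{2(|\ell_a|+2m_a)} .
\]
If $j\ge1$, then $q+\sum_{|a|>M_{j-1}}m_a\ge3$.
\end{lemma}
\begin{proof}
Group the monomials of $Q_j$ according to what remains when the actions $I_a$, $|a|>M_j$, are removed. Only the bound on $G$ needs proof.

Let $Y$ be the set of modes with $|a|>M_j$ and $\ell_a=0$. At most $2n+2$ modes above $M_j$ lie outside $Y$. Expand $G$ in their actions. This gives $O(n^2)$ terms, each a monomial in these actions times a form of degree at most two in $(I_a)_{a\in Y}$. Apart from the squares $I_a^2$, the coefficients of such a form are symmetric coefficients of $K_n$ multiplied by one common factor, which is at most $\nu^3(2n+2)^4\#(\ell,m)$. For the squares the factor is smaller.

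These coefficients satisfy \eqref{tn} in each index from $Y$, with $D(\bs q)\le C^n\prod\ja a^{2(|\ell_a|+2m_a)}$. We apply Lemma \ref{hilbert}, and we write $\sum_YI_a$ as $\mm_j$ minus at most $2n+2$ coordinates of $I_{>j}$. Making the same choices for $\ell$ and $-\ell$ preserves reality.
\end{proof}

\section{KAM iteration with adapted weights}\label{s5}

\subsection{Cubes, weights and norms}
Let $d_j$ be the power of $2$ in $(\frac12\nu r_j^{1+2\eta},\nu r_j^{1+2\eta}]$, and let $d_j'=\nu^2r_j^{1+\delta/4}$. A \emph{cube of level $j$} is a half-open dyadic cube of side $d_j$ in $[0,\infty)^{2N+1}$. Let $\mc G_0$ be the compact set of all $\xi$ such that
\begin{equation}\label{G0}
\nu^2\ja a^{-3/2}\le\xi_a/\sigma_a^2\le\Lambda_a,\qquad|\xi_a-nd_j|\ge d_j'\qquad(|a|\le N,\ j\ge0,\ n\ge1).
\end{equation}
In every cube that meets $\mc G_0$ we choose a point of $\mc G_0$, called its \emph{centre}. By \eqref{tail}, two points of $\mc G_0$ in the same cube of level $j$ satisfy
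\begin{equation}\label{diam}
|\xi-\xi'|_1\le3M_jd_j+\nu r_j^2\le\nu r_j/100 .
\end{equation}

Fix a cube $\mathsf C_j$ of level $j$ that meets $\mc G_0$, with ancestors $\mathsf C_0\supset\dots\supset\mathsf C_{j-1}$. If $\hat\xi$ is its centre, put $y_j=(\sum\hat\xi_a,\hat\xi)$. For $0\le\varsigma\le1$, let $B_{j,\varsigma}$ be the complex Euclidean ball of centre $y_j$ and radius $(1-\varsigma/2)\nu r_j$. By \eqref{diam},
\begin{equation}\label{balls}
B_{j,0}\subset\{y:|y-y_i|<\nu r_i/4\}\qquad(i<j).
\end{equation}

\emph{Radii.} At level $j$, a mode $a$ is \emph{low} if $x_a\le L_{j-1}$, \emph{high} if $x_a>20L_{j+1}$, and \emph{middle} otherwise. At level $0$ all modes are high. Put $\kappa_0(a)=L_0$. Let $\kappa_{j+1}(a)-\kappa_j(a)$ be $L_{j+1}-L_j$ times $1$, $\frac23$ or $0$, according as $a$ is high, middle or low at level $j$.

Let $j_1$ be the first level at which $a$ is not high, and $j_2$ the first at which it is low. Then $\kappa_j(a)=\frac13L_{\min(j,j_1)}+\frac23L_{\min(j,j_2)}$, with $L_{j_1}<x_a/20$ and $L_{j_2}<1.01^2x_a$. Hence
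\begin{equation}\label{kappa}
\kappa_j(a)\le\min\big\{L_j,\ \tfrac23L_j+\tfrac1{60}x_a,\ 0.7x_a\big\}.
\end{equation}
Define
\[
\varrho_j(a)=2e^{-\kappa_j(a)/2}\min(1,M_j/|a|)^4 .
\]
By \eqref{basic} and \eqref{kappa}, $\varrho_j(a)\ge b_a$. Moreover,
\begin{equation}\label{shrink}
\frac{\varrho_{j+1}(a)}{\varrho_j(a)}\le\begin{cases}(r_{j+1}/r_j)^{1/2-4\eta}&\text{if $a$ is high at level $j$},\\(r_{j+1}/r_j)^{1/3}&\text{if $a$ is not low at level $j$}.\end{cases}
\end{equation}
Once $a$ is low, $\varrho_j(a)$ has a constant value, which we write as $b_ae^{\beta_a}$. By \eqref{basic} and \eqref{kappa}, $\beta_a\ge0.14x_a$.

\emph{Weights.} Lemma \ref{iter} below attaches a set of resonances to every admissible cube. Admissibility is defined by induction. Suppose that $\mathsf C_0,\dots,\mathsf C_{j-1}$ are admissible, with sets $\mc R_0,\dots,\mc R_{j-1}$. Put
\[
\psi_j(k)=\inf_T\Big(\sum_{\text{leaves of }T}\beta_a-L(T)\Big).
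\]
The infimum is over the forests whose clusters have levels less than $j$, and whose leaves carry vectors $\pm e_a$ with sum $k$. We call $\mathsf C_j$ \emph{admissible} if
\begin{equation}\label{adm}
\psi_j(k)\ge\frac18\sum_ax_a|k_a|\quad\text{for all }k.
\end{equation}
By taking disjoint unions of forests, or by adding one cluster containing all leaves, we see that
\begin{equation}\label{psi}
\begin{gathered}
\psi_j(k+k')\le\psi_j(k)+\psi_j(k'),\qquad\psi_j(k)\le\sum_a\beta_a|k_a|,\\
\psi_{j+1}(k)\le\psi_j(k)-L_j\mathbf 1_{k\in\mc R_j}.
\end{gathered}
\end{equation}

Let $\mathsf C_j$ be admissible. Write $\ell=k+l$, where the \emph{low part} $k$ is the restriction of $\ell$ to the low modes. Put $\hat b_a=b_a$ for low modes and $\hat b_a=\varrho_j(a)$ for the others, and define
\[
W_j(\ell)=e^{\psi_j(k)}\prod_a\hat b_a^{|\ell_a|}\ \ge\ \prod_ab_a^{|\ell_a|}.
\]
From \eqref{psi} we obtain
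\begin{equation}\label{Wdec}
W_{j+1}(\ell)\le W_j(\ell)\,e^{-L_j\mathbf 1_{k\in\mc R_j}}\prod_a\Big(\frac{\varrho_{j+1}(a)}{\varrho_j(a)}\Big)^{|l_a|}.
\end{equation}

\emph{Norms.} Let $[\ell]=|\ell|_1+|E(\ell)|^{1/2}$, which is subadditive. Put $\bar\lambda=\alpha+\rho+s$, $\lambda_0=\bar\lambda+2$ and $\lambda_{j+1}=\lambda_j-2/L_j$, so that $\lambda_j\ge\bar\lambda+1$. For a series \eqref{series} with holomorphic coefficients, set
\[
\|f\|_{j,\varsigma}=\sum_\ell W_j(\ell)\,e^{(\lambda_j-\varsigma/L_j)[\ell]}\sup_{B_{j,\varsigma}}|f_\ell|,\qquad\|f\|_j=\|f\|_{j,0}.
\]
This norm bounds $|f(z)|$ whenever $y(z)\in B_{j,\varsigma}$ and $|z_a|\le b_a$ for all $a$. For an admissible $\mathsf C_{j+1}\subset\mathsf C_j$ we have $\|f\|_{j+1}\le\|f\|_{j,1}$.

The Poisson bracket of series is computed by
\begin{equation}\label{formal}
\{z^\ell f,z^{\ell'}g\}=\ii z^{\ell+\ell'}I^c\Big(g\,\partial_{\ell'}f-f\,\partial_\ell g-fg\sum_a\frac{\ell_a^+\ell_a'^-\,-\,\ell_a^-\ell_a'^+}{I_a}\Big).
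\end{equation}
Here $\partial_\ell=\sum\ell_a(\partial_{I_a}+\partial_\mm)$ and $2c_a=|\ell_a|+|\ell_a'|-|\ell_a+\ell_a'|$. A division by $I_a$ occurs only when $c_a\ge1$. We call $g$ \emph{active} if only vectors supported in $|a|\le M_j$ occur in it.

\begin{lemma}\label{br2}
Let $g$ be active, $\varsigma_0\le\varsigma<\varsigma'\le1$ and $\varsigma'\ge\varsigma_0+\frac1{12}$. Then
\[
\|\{f,g\}\|_{j,\varsigma'}\le\frac{CL_j^2}{(\varsigma'-\varsigma)\nu r_j}\|f\|_{j,\varsigma}\|g\|_{j,\varsigma_0}.
\]
Consequently, with $\mathrm{ad}_gf=\{f,g\}$ and $\varsigma_0\le\frac56$,
\begin{equation}\label{lie}
\frac1{n!}\|\mathrm{ad}_g^nf\|_{j,\varsigma_0+1/6}\le\Big(\frac{CL_j^2\|g\|_{j,\varsigma_0}}{\nu r_j}\Big)^n\|f\|_{j,\varsigma_0}.
\end{equation}
\end{lemma}
\begin{proof}
In \eqref{formal}, $c$ is supported in $|a|\le M_j$. For these modes, both $r_j$ and $\sup_{B_{j,0}}|I_a|\le\frac12b_a^2+\nu r_j$ are at most $\hat b_a^2$. Subadditivity of $\psi_j$ gives
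\[
W_j(\ell+\ell')\prod_a\hat b_a^{2c_a}\le W_j(\ell)W_j(\ell').
\]
By Cauchy's estimate, the three terms of \eqref{formal} cost at most the factors
\[
\frac{C|\ell'|_1}{(\varsigma'-\varsigma)\nu r_j},\qquad\frac{C|\ell|_1}{\nu r_j},\qquad\frac{|\ell|_1|\ell'|_1}{r_j}.
\]
The exponential weights absorb $|\ell'|_1$ at the cost $CL_j$, and $|\ell|_1$ at the cost $L_j/(\varsigma'-\varsigma)$. For \eqref{lie}, divide $[\varsigma_0+\frac1{12},\varsigma_0+\frac16]$ into $n$ equal parts and use $n^n\le e^nn!$.
\end{proof}

The next lemma will show that every mode moves little compared with its own size.

\begin{lemma}\label{rel}
Let $\ell=k+l$ be supported in $|a|\le M_j$, with $|l|_1\le5$. If $\ell_a\ne0$, then
\[
\prod_{a'}b_{a'}^{|\ell_{a'}|}\le CL_j^3\,\frac{\sigma_a^2}{r_j}\,W_j(\ell)\,e^{\bar\lambda|E(\ell)|^{1/2}}.
\]
\end{lemma}
\begin{proof}
Write $L=L_j$. Let $\Gamma(x)=x^2/(4L)$ for $0\le x\le2L$ and $\Gamma(x)=x-L$ for $x\ge2L$. Then $\Gamma(x)\ge x-L$, and $X\mapsto\Gamma(\sqrt X)$ is concave, hence subadditive. We have $x_{a'}-\kappa_j(a')\ge\Gamma(x_{a'})$ for every mode. To see this, use the third, second and first bound of \eqref{kappa} in the ranges $x_{a'}\le L$, $L\le x_{a'}\le2L$ and $x_{a'}\ge2L$, respectively. For low modes, $x_{a'}/4\ge\Gamma(x_{a'})$. Also $\Lambda_{a'}\le CL$ for $|a'|\le M_j$.

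List the modes of $\ell$ with multiplicity as $a_1=a,a_2,\dots$. By \eqref{adm},
\[
\prod_ib_{a_i}\le CL^3\,W_j(\ell)\exp\Big(-\frac12\sum_i\Gamma(x_{a_i})\Big).
\]
Let $Y^2=\sum_{i\ge2}a_i^2$, so that $|a|\le Y+|E(\ell)|^{1/2}$. For small $\eps$, the function $x(X)=\ln(1/\nu)+2w(X)$ increases on $X>0$, while $x(X)/X$ decreases. Hence $x(Y)^2\le\sum_{i\ge2}x_{a_i}^2$. Moreover $x_a\le x(Y)+2\bar\lambda|E(\ell)|^{1/2}$. Therefore
\[
\sum_i\Gamma(x_{a_i})\ge(x_a-L)+(x(Y)-L)\ge2x_a-2L-2\bar\lambda|E(\ell)|^{1/2}.\qedhere
\]
\end{proof}

\subsection{The iterative lemma}
Define the real domains
\[
\mc D_j=\big\{z:\ |z_a|<(\tfrac34+r_j^{\delta/2})b_a\ \forall a,\quad|y(z)-y_j|<\nu r_j/10\big\}.
\]
By \eqref{diam}, $\mc D_j$ contains every point whose actions lie in $\mathsf C_j\cap\mc G_0$. The induction hypothesis at an admissible cube $\mathsf C_j$ is that, on $\mc D_j$,
\begin{equation}\label{ind}
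\tilde H\circ\Psi_j=\nu^{-3}H_0+h_j+P_j+\sum_{i\ge j}Q_i\circ\Psi_j,\qquad\|P_j\|_j\le\nu^3r_j^{2-20\eta}.
\end{equation}
Here $\Psi_j=\Phi_0\circ\dots\circ\Phi_{j-1}$ and $h_j(y)=Z_4+\sum_{i<j}\Delta_i$ come from the earlier steps, and $P_j$ is real, balanced, and has no term with $\ell=0$. For $j=0$ this holds with $\Psi_0=\mathrm{id}$ and $P_0=0$. The frequencies at level $j$ are
\[
\omega_{j,a}=\nu^{-3}a^2+(\partial_{I_a}+\partial_\mm)h_j(y_j).
\]
Let $\mc E_j$ be the set of balanced $\ell=k+l\ne0$ such that
\[
[\ell]\le L_j^2,\qquad|l|_1\le5,\qquad\sum_{a\text{ high}}|l_a|\le3 .
\]
By Lemma \ref{three} and \eqref{tail}, these vectors are supported in $|a|\le L_j^4(1+3M_j^{1/20})\le M_j$. The set of resonances of $\mathsf C_j$ is
\begin{equation}\label{Rj}
\mc R_j=\{\text{low parts of those }\ell\in\mc E_j\text{ for which }|\ell\cdot\omega_j|<\gamma_j\}.
\end{equation}

\begin{lemma}\label{iter}
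Let $\mathsf C_j$ be admissible. Assume \eqref{ind}, and assume the conclusions below at the levels less than $j$. Then $0\notin\mc R_j$, and there are a real function $\Delta_j(y)$, an injective symplectic map $\Phi_j$ on $\mc D_j$ and a linear operator $\mc T_j$ on series with the following properties.
\begin{enumerate}[(i)]
\item $\Delta_j$ is holomorphic on $B_{j,1}$, where $|\Delta_j|\le\nu^3r_j^{2+\delta/2}$.
\item For $z\in\mc D_j$ and $z'=\Phi_j(z)$,
\begin{gather*}
\big||z_a'|-|z_a|\big|\le\nu^2r_j^{3\delta/4}\sigma_a\mathbf 1_{|a|\le M_j},\\
|I(z')-I(z)|_1\le\nu^2r_j^{1+\delta/2},\qquad|z'-z|_1\le r_j^{\delta/2}.
\end{gather*}
The map $\Phi_j^{-1}$ is Lipschitz for $|\cdot|_1$, with a constant that may depend on $j$ and $\eps$ but not on $N$ or the cube.
\item If $\|f\|_j<\infty$, then $f\circ\Phi_j=\mc T_jf$ on $\mc D_j$, and $\|\mc T_jf-f\|_{j,1}\le r_j^{\delta/2}\|f\|_j$. The operator $\mc T_j$ commutes with multiplication by $I_a$ for $|a|>M_j$, and by $\mm_i$ for $i\ge j$.
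\item For every admissible $\mathsf C_{j+1}\subset\mathsf C_j$, we have $\Phi_j(\mc D_{j+1})\subset\mc D_j$, and \eqref{ind} holds at level $j+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $r=r_j$ and $L=L_j$.

1) \emph{The term $Q_j$.} Let $j(a)$ be the least $i\ge0$ with $|a|\le M_i$. By \eqref{basic} and \eqref{tail}, $|I_a|\le2r_{j(a)}$ on $B_{j(a),0}$, and $|\mm_j|+|I_{>j}|\le M_jr$ on $B_{j,0}$. Take a term $z^\ell I^mG_{\ell mq}$ from Lemma \ref{dec}. By (iii), each factor $I_a$ commutes with the operators $\mc T_i$ for $i<j(a)$, so it can be estimated at level $j(a)$. Likewise $G_{\ell mq}$ can be estimated at level $j$. Since $[\ell]\le3n+2$, the norm $\|\mc T_{j-1}\cdots\mc T_0(z^\ell I^mG_{\ell mq})\|_j$ is at most
\[
\nu^3C^n\#(\ell,m)\,(M_jr)^q\prod_a\big(\ja a^2\varrho_0(a)\big)^{|\ell_a|}\big(\ja a^2r_{j(a)}^{1/2}\big)^{2m_a}.
\]
Put $v_a=\ja a^2(r_0^{-5/12}\varrho_0(a)+r_{j(a)}^{1/12})$. The last expression is at most
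\[
\nu^3r^{5/2}C^n\#(\ell,m)\prod_av_a^{|\ell_a|+2m_a}.
\]
For $j=0$ this uses $2n+2\ge6$, and for $j\ge1$ it uses the last assertion of Lemma \ref{dec}. We have $\sum v_a\le C\sum_iM_i^3r_i^{1/12}=o(1)$. The terms with $|\ell|_1+2|m|_1=p$ have $n\le p+1$, so they contribute at most $\nu^3r^{5/2}C^{p+1}(2\sum v_a)^p$. Hence $Q_j\circ\Psi_j$ is represented by a real balanced series $\tilde Q_j$ with
\[
\|\tilde Q_j\|_j\le C\nu^3r^{5/2}.
\]

2) \emph{Frequencies.} By (i), \eqref{balls} and Cauchy's estimate, on $B_{j,0}$,
\begin{equation}\label{hess}
|\nabla\Delta_i|\le C\nu^2r_i^{1+\delta/2},\qquad\|\nabla^2\Delta_i\|\le C\nu r_i^{\delta/2}\qquad(i<j).
\end{equation}
So $h_j$ has bounded gradient and Hessian there. If $\ell\in\mc E_j$ has low part $0$, then $\ell=e_{a_1}+e_{a_2}-e_{a_3}-e_{a_4}$ without cancellation. In that case $|E(\ell)|=2|a_1-a_3||a_1-a_4|\ge2$, and $|\ell\cdot\omega_j|\ge1$. Thus $0\notin\mc R_j$.

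Let $F$ be $h_j+P_j+\tilde Q_j$ minus the affine Taylor polynomial of $h_j$ at $y_j$. Up to a constant and the terms $Q_i\circ\Psi_j$ with $i>j$, the Hamiltonian is $\omega_j\cdot I+F$. Writing $F_0$ for the term $\ell=0$, we have
\begin{equation}\label{F}
\|F\|_j\le\tfrac12\nu^2r^{2-20\eta},\qquad\|F-F_0\|_j\le2\nu^3r^{2-20\eta}.
\end{equation}

3) \emph{Six normal form steps.} Let $\Pi$ keep the terms with $\ell\in\mc E_j$ and $|\ell\cdot\omega_j|\ge\gamma_j$. Start from $F^0=F$. For $i=0,\dots,5$, let $\chi^i$ have the coefficients $\ii(\Pi F^i)_\ell/(\ell\cdot\omega_j)$. It is real, balanced and active, and $\{\omega_j\cdot I,\chi^i\}=-\Pi F^i$. Hence $\exp(\mathrm{ad}_{\chi^i})(\omega_j\cdot I+F^i)=\omega_j\cdot I+F^{i+1}$, where
\[
F^{i+1}=(1-\Pi)F^i+S^i,\qquad S^i=\sum_{n\ge1}\frac1{n!}\mathrm{ad}_{\chi^i}^n\Big(F^i-\frac{\Pi F^i}{n+1}\Big).
\]
We have $\|\chi^i\|_{j,i/6}\le\gamma_j^{-1}\|\Pi F^i\|_{j,i/6}$ and $\Pi F^{i+1}=\Pi S^i$. Also $CL^2r^{\delta-20\eta}\le r^{3\delta/4}$. So \eqref{lie} and induction on $i$ give $\|F^i\|_{j,i/6}\le\nu^2r^{2-20\eta}$ and
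\begin{equation}\label{chi}
\|\chi^i\|_{j,i/6}\le2\nu^2r^{1+\delta-20\eta},\qquad\|S^i\|_{j,(i+1)/6}\le2\nu^3r^{2-20\eta+3(i+1)\delta/4}.
\end{equation}
Put
\[
\Delta_j=\Big(\tilde Q_j+\sum_iS^i\Big)_0,\qquad P_{j+1}=F^6-F_0^6,\qquad\mc T_j=\exp(\mathrm{ad}_{\chi^5})\cdots\exp(\mathrm{ad}_{\chi^0}).
\]
Since $20\eta<\delta/4$, (i) holds. The norm bound in (iii) follows from \eqref{lie} and \eqref{chi}. The commutation follows from \eqref{formal}, because $\partial_\ell$ annihilates the listed multipliers when $\ell\in\mc E_j$.

4) \emph{The flows.} Consider the region where $|y(z)-y_j|\le\nu r/4$ and $|z_a|\le b_a$ for all $a$. There, for $\chi=\chi^i$ and $\|\chi\|=\|\chi^i\|_{j,i/6}$,
\[
|\{I_a,\chi\}|\le CL^5|z_a|\sigma_a\frac{\|\chi\|}r\mathbf 1_{|a|\le M_j},\qquad\sum_a|\{I_a,\chi\}|\le L^2\|\chi\| .
\]
The first bound follows from Lemma \ref{rel}, after extracting the factor $|z_a|/b_a$. By Cauchy's estimate and $\hat b_a^2\ge r$ for $|a|\le M_j$, the vector field of $\chi$ has $|\cdot|_1$-norm at most $CL^2\|\chi\|/(\nu r)$.

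By \eqref{chi}, the six time-one flows can be composed on $\mc D_j$ without leaving the region. Let $\Phi_j$ be their composition, with the flow of $\chi^0$ outermost. It satisfies the three estimates of (ii). Taylor's formula along the trajectories and \eqref{lie} give $f\circ\Phi_j=\mc T_jf$. The inclusion $\Phi_j(\mc D_{j+1})\subset\mc D_j$ follows from (ii) and \eqref{diam}.

The number of terms of $\chi$, their degrees and their coefficients are bounded independently of $N$ and of the cube. So its vector field is holomorphic and uniformly bounded on a complex $|\cdot|_1$-neighbourhood of the region, of radius $\nu r/C$. It is therefore uniformly Lipschitz on the region, and Gronwall's lemma gives the last claim of (ii).

5) \emph{The new perturbation.} We have $F^6=(1-\Pi)(F+\sum S^i)+\Pi S^5$. Let $\ell\ne0$ be balanced and not kept by $\Pi$. From $\|\cdot\|_{j,1}$ to $\|\cdot\|_{j+1}$, its weight is multiplied by at most:
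\begin{itemize}
\item $e^{-[\ell]/L}\le r$, if $[\ell]>L^2$;
\item $(r_{j+1}/r)^2$, if $|l|_1\ge6$, by \eqref{shrink} and \eqref{Wdec};
\item $(r_{j+1}/r)^{2-16\eta}$, if $\ell$ has at least four high factors, for the same reason;
\item $r$, if $\ell\in\mc E_j$, because then its low part is in $\mc R_j$ and \eqref{Wdec} applies.
\end{itemize}
These cases are exhaustive. Since $r_{j+1}/r=r^{2\delta}$, \eqref{F} and \eqref{chi} give
\[
\|P_{j+1}\|_{j+1}\le\nu^3r^{2-20\eta}\big(3(r_{j+1}/r)^{2-16\eta}+2r^{9\delta/2}\big)\le\nu^3r_{j+1}^{2-20\eta}.\qedhere
\]
\end{proof}

\section{Measure estimate}\label{s6}
Under $\PP$ the actions $\xi_a$ are independent and exponentially distributed, with means $\sigma_a^2$. Let $\mc G$ be the set of $\xi\in\mc G_0$ whose cubes of all levels are admissible. At each level, the cubes cut $\mc G_0$ into finitely many compact pieces, so $\mc G$ is compact.

\begin{lemma}\label{meas}
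$\PP(\xi\notin\mc G)=o(\nu)$.
\end{lemma}

The proof rests on two lemmas.

\begin{lemma}\label{m1}
$\PP(\xi\notin\mc G_0)=o(\nu)$.
\end{lemma}
\begin{proof}
The first condition in \eqref{G0} fails with probability at most $\sum_a(\nu^2\ja a^{-3/2}+\eps^2\ja a^{-2})$. When it holds, \eqref{tail} shows that the second can fail at level $j$ only for $|a|\le M_j$. The density $p$ of $\xi_a$ is nonincreasing, so this has probability at most
\[
2d_j'\sum_{n\ge1}p\big((n-\tfrac12)d_j\big)\le4d_j'/d_j .
\]
The sum over $a$ and $j$ is at most $C\nu\sum_jr_j^{\delta/4-3\eta}$.
\end{proof}

Let $\mathscr A_j$ be generated by the cubes of level $j$. Let $\mc R_j(\xi)$ be the set \eqref{Rj} if the cube of level $j$ containing $\xi$ is admissible, and the empty set otherwise. Note that $\mc R_0=\emptyset$.

\begin{lemma}\label{m2}
These random sets satisfy \eqref{joint}.
\end{lemma}
\begin{proof}
1) \emph{Twist.} Consider two admissible cubes of level $j$, and mark the objects of the second by a prime. For balanced $\ell$,
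\[
\ell\cdot\omega_j=\nu^{-3}E(\ell)+\ell\cdot(-\varphi'(0)\hat\xi+\Omega),\qquad\Omega=\sum_{i<j}\nabla_I\Delta_i(y_j).
\]
We claim that
\begin{equation}\label{twist}
|\Omega-\Omega'|\le o(1)\,|y_j-y_j'| .
\end{equation}
If the ancestors of level $i$ coincide, use the second bound of \eqref{hess}, which holds on the convex set in \eqref{balls}. If they differ, then $|y_j-y_j'|\ge d_i'$ by \eqref{G0}, while both gradients are at most $Cr_i^{\delta/4}d_i'$. Summing over $i$ gives \eqref{twist}.

2) \emph{Resonant slices are short.} Let $k_1,\dots,k_d$ be separated. We may assume that they are supported on low modes, so $d\le3M_j$. Fix $\ell_i=k_i+l_i\in\mc E_j$; there are at most $(4M_j+3)^{5d}$ choices. Let $\mc A$ be the event that the cube of level $j$ is admissible and $|\ell_i\cdot\omega_j|<\gamma_j$ for all $i$.

For $\tau\in\R^d$ put $k(\tau)=\sum\tau_ik_i$ and $l(\tau)=\sum\tau_il_i$. Separation gives $|k(\tau)|\ge|\tau|$. The linear map $\tau\mapsto(l(\tau),\sum_al(\tau)_a)$ has squared Hilbert--Schmidt norm at most $50d$. So it has norm at most $10$ on a subspace $V$ of dimension $d'\ge d/2$. The masses of $k(\tau)$ and $l(\tau)$ are opposite.

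Suppose that $\xi,\xi'\in\mc A$ and $\xi-\xi'=k(\tau)$ with $\tau\in V$. By \eqref{tail}, the centres of their cubes satisfy $|\hat\xi-\hat\xi'-k(\tau)|_1\le\nu r_j$. Thus $|y_j-y_j'|\le11|k(\tau)|+2\nu r_j$. Subtract the resonance conditions, multiply by $\tau_i$ and add:
\[
\big|(k(\tau)+l(\tau))\cdot\big(-\varphi'(0)(\hat\xi-\hat\xi')+\Omega-\Omega'\big)\big|\le2\gamma_j\sqrt d\,|\tau| .
\]
Since $l(\tau)\perp k(\tau)$ and $|l(\tau)|\le10|k(\tau)|$, \eqref{twist} gives $|k(\tau)|\le C\gamma_j\sqrt d$. So $\mc A$ meets every translate of $k(V)$ in a set of diameter at most $C\gamma_j\sqrt d$.

3) \emph{Averaging.} Put $D=d_{j-1}$ for the law conditioned on $\mathscr A_{j-1}$, and $D=r_{j-1}$ for the unconditioned law. In both cases the coordinates are independent. A low mode has $\sigma_a^2\ge r_{j-1}$, so its density is nonincreasing on an interval, zero elsewhere, and at most $3/D$.

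Fix the other coordinates, and let $p$ be the joint density of the low ones. Put $R=D/M_j^2$ and $\tilde p(\xi)=\sup_{|v|\le R}p(\xi+v)$. Then $\int\tilde p\le(1+6R/D)^{3M_j}\le2$. Averaging over $v$ in the ball of radius $R$ of $k(V)$,
\[
\int\mathbf 1_{\mc A}\,p\le\int\tilde p(\xi)\,\operatorname{avg}_v\mathbf 1_{\mc A}(\xi+v)\,d\xi\le2\big(C\gamma_jM_j^{5/2}/D\big)^{d'}.
\]
We have $1-\delta-1/1.01>0.0049$. So the right side is at most $r_j^{0.004d'}$ in the conditioned case and $(\nu r_j^{0.004})^{d'}$ in the other. Summing over the choices of the $l_i$ gives \eqref{joint}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{meas}]
By Lemmas \ref{m1} and \ref{m2} and Proposition \ref{p2}, outside an event of probability $o(\nu)$ we have $\xi\in\mc G_0$, and every forest satisfies
\[
L(T)\le10^6|T|\le0.01\sum_{\text{leaves}}x_a .
\]
The last inequality is \eqref{basic}. Since $\beta_a\ge0.14x_a$, induction on $j$ shows that \eqref{adm} holds for every cube containing $\xi$.
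\end{proof}

\section{Proof of Theorem \ref{main}}\label{s7}

\subsection{Invariant tori of the truncated equation}\label{tori}
Let $\mc K=\{\zeta:I(\zeta)\in\mc G\}$. For $\zeta\in\mc K$, define $\Psi_j(\zeta)$ by means of the cubes containing $I(\zeta)$. Its coordinates are the values of the series $Z_a^j=\mc T_{j-1}\cdots\mc T_0z_a$. By Lemma \ref{iter}(iii),
\[
\|Z_a^j\|_j\le2\|z_a\|_0,\qquad\|Z_a^{j+1}-Z_a^j\|_{j+1}\le2r_j^{\delta/2}\|z_a\|_0,
\]
and $\|z_a\|_0$ does not depend on $N$. So $\Psi_j$ converges uniformly on $\mc K$ to a continuous map $\Psi$. By \eqref{hess}, the frequencies $\omega_j$ converge to some $\omega$, with
\[
|\omega_a-\omega_{j,a}|\le C\nu r_j,\qquad|\omega_a-\nu^{-3}a^2|\le C .
\]

For large $j$, all modes are low and $\tilde H\circ\Psi_j=\mathrm{const}+\omega_j\cdot I+F$, with $F$ as in \eqref{F}. Since $\Psi_j$ is symplectic,
\[
\{z_a,\tilde H\}\circ\Psi_j=\{Z_a^j,\omega_j\cdot I\}+\{Z_a^j,F\}.
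\]
By Lemma \ref{br2}, the last term tends to $0$ uniformly on the torus $\{e^{\ii\vartheta}\zeta\}$. Integrate along $e^{-\ii\omega_jt}e^{\ii\vartheta}\zeta$ and let $j\to\infty$. With
\[
U_\zeta(\vartheta)=\phi\circ\Psi(e^{\ii\vartheta}\zeta),
\]
we find that $t\mapsto U_\zeta(\vartheta-\omega t)$ is a trajectory of $H$ for every $\vartheta$. We record four properties, all uniform in $N$ and $\zeta$.

(a) \emph{Actions.} By Lemma \ref{iter}(ii), \eqref{phimove} and \eqref{G0},
\begin{equation}\label{final}
\big||U_\zeta(\vartheta)_a|-|\zeta_a|\big|\le\nu^2r_0^{\delta/2}\sigma_a\ja a^{-3/4},\qquad\nu\ja a^{-3/4}\le|\zeta_a|/\sigma_a\le\Lambda_a^{1/2}.
\end{equation}

(b) \emph{Equicontinuity.} When all modes are low, \eqref{adm} and \eqref{basic} give $|\zeta^\ell|\sum_{a'}\ja{a'}|\ell_{a'}|\le W_j(\ell)$. Hence
\[
|\Psi(e^{\ii\vartheta}\zeta)_a-\Psi(e^{\ii\vartheta'}\zeta)_a|\le2\|z_a\|_0\sup_{a'}|\vartheta_{a'}-\vartheta_{a'}'|/\ja{a'}.
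\]
These coordinates are bounded by the summable sequence $b_a$, and $\phi$ is Lipschitz. So the maps $U_\zeta:\T^\Z\to\mc W$ are equicontinuous, with values in the compact set $\{|z_a|\le b_a\ \forall a\}$.

(c) \emph{Injectivity.} By Lemma \ref{iter}(ii), for every $j$ there is $C_j$, depending on $\eps$ but not on $N$ or $\zeta$, such that
\[
|e^{\ii\vartheta}\zeta-e^{\ii\vartheta'}\zeta|_1\le C_j|U_\zeta(\vartheta)-U_\zeta(\vartheta')|_1+4r_j^{\delta/2}.
\]

(d) \emph{Non-resonance.} Let $\ell\ne0$ be balanced and supported in $|a|\le N$. Choose $j$, independently of $N$, so large that $\ell$ is supported on low modes, $\ell\in\mc E_j$ and $L_j>\sum\beta_a|\ell_a|$. If $\ell\in\mc R_j$, then $\psi_{j+1}(\ell)<0$ by \eqref{psi}, which contradicts \eqref{adm}. Thus $|\ell\cdot\omega|\ge\gamma_j-CL_j^2\nu r_j\ge\gamma_j/2$.

\subsection{Measure of the union of the tori}
We first show that $\Psi_j$ is injective on $\mc K$. Let $\zeta\in\mc K$ and $i<j$. The actions of $\Phi_i\circ\dots\circ\Phi_{j-1}(\zeta)$ are within $2\nu^2r_i^{1+\delta/2}<d_i'$ of $I(\zeta)$. By \eqref{G0}, they lie in the same cube of level $i$ as $I(\zeta)$. So $\Psi_j(\zeta)$ determines $\mathsf C_0$, and hence $\Phi_0$. Its image under $\Phi_0^{-1}$ determines $\mathsf C_1$, and so on until $\zeta$ is recovered.

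Being injective and piecewise symplectic, $\Psi_j$ preserves Lebesgue measure on $\mc K$. By Lemma \ref{iter}(ii), $|\mc N\circ\Psi_j-\mc N|\le\nu^2$ on $\mc K$. Thus $\PP(\Psi_j(\mc K))\ge e^{-\nu^2}\PP(\mc K)$. Every neighbourhood of the compact set $\Psi(\mc K)$ contains $\Psi_j(\mc K)$ for large $j$, so $\Psi(\mc K)$ obeys the same bound. By \eqref{phimove} and Lemma \ref{meas}, the compact set $\mc V^N=\phi\circ\Psi(\mc K)$ satisfies
\[
\PP(\mc V^N)\ge1-o(\nu)\ge1-\eps^{1/2}.
\]

\subsection{Removal of the truncation}\label{limit}
Let $\mc V$ be the set of $z\in\mc W$ whose truncation to $|a|\le N$ lies in $\mc V^N$ for infinitely many $N$. Put $\mc V_\eps=\nu^{3/2}\mc V$. By Fatou's lemma, the datum \eqref{data} lies in $\mc V_\eps$ with probability at least $1-\eps^{1/2}$.

Let $z\in\mc V$. For infinitely many $N$, Subsection \ref{tori} gives $U^N=U_{\zeta^N}$ and $\omega^N$ such that $U^N(0)$ is the truncation of $z$. By (b) and the Arzel\`a--Ascoli theorem, along a subsequence $U^N\to U$ uniformly on $\T^\Z$. We may also assume that $\omega^N\to\omega$ and $\zeta^N\to\zeta$ in each coordinate. Then $U(0)=z$, and \eqref{final} passes to the limit. In particular no $\zeta_a$ vanishes, so (c) shows that $U$ is injective. Property (d) gives the non-resonance of $\omega$.

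The nonlinearity is continuous on a ball of $\mc W$. So we can pass to the limit in the integral equation of each Fourier coefficient, and $U(\vartheta-\omega t)$ solves the rescaled form of \eqref{nls}. Multiplying $U$ by $\nu^{3/2}$ and $\omega$ by $\nu^3$ gives (ii).

Finally, \eqref{final} gives, in the variables $z$,
\[
|I_a(t)-I_a(0)|\le Cr_0^{\delta/2}\min\big\{\nu^2\Lambda_a^{1/2}\ja a^{-3/4}\sigma_a^2,\ \nu I_a(0)\big\}.
\]
Here $r_0$ is a positive power of $\eps$, and $\nu^3\sigma_a^2=\eps^2e^{-2w(a)}$. This proves \eqref{stab}.\qed

\begin{proof}[Proof of Corollary \ref{c1}]
Take $\alpha=0$ and $s=1$. Since $\ja a^2=a^2+1$, the density of $\mu$ with respect to the law of $(g_ae^{-w(a)})_a$ is a constant times $e^{\|v\|_{\rho,\theta}^2}\mathbf 1_{\|v\|_{\rho,\theta}<1}$. This density is bounded, so Theorem \ref{main} gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
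Let $q_a$ be the power of $2$ in $(\sigma_a^2/2,\sigma_a^2]$. In Section \ref{s6}, take the $\xi_a$ independent and uniform on $[q_a,2q_a)$ instead. The first condition in \eqref{G0} then always holds. Since the intervals are dyadic, the bound $4d_j'/d_j$ in Lemma \ref{m1} and the bound $3/D$ in Lemma \ref{m2} remain valid. Nothing else about the law was used. So for every $N$ there is $\zeta^N\in\mc K$ with $\frac12\le|\zeta_a^N|^2/\sigma_a^2\le2$. Pass to the limit as above and use \eqref{final}.
\end{proof}

\appendix
\section{}
\begin{lemma}\label{three}
Let $\ell=k+l$ be any decomposition of a vector of zero momentum with $|l|_1\le3$, and let $S=\sum|a||k_a|$. If $\ell_a\ne0$, then $|a|\le|E(\ell)|+3S^2$.
\end{lemma}
\begin{proof}
The modes of $k$ are at most $S$. Let $p$ be the momentum of $l$, so that $|p|\le S$ and $|E(l)|\le|E(\ell)|+S^2$. It suffices to bound the modes of $l$ by $|E(l)|+2p^2$. This is clear if all entries of $l$ have the same sign. If $l=e_a-e_b$ with $a\ne b$, then $p=a-b$ and $|a+b|\le|E(l)|$.

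Up to sign, there remains $l=e_a+e_b-e_c$ with $c\ne a,b$. Then $p^2-E(l)=2(a-c)(b-c)$, so $|a-c|+|b-c|\le p^2+|E(l)|$. We conclude from $a=p-(b-c)$, $b=p-(a-c)$ and $c=p-(a-c)-(b-c)$.
\end{proof}

\begin{lemma}\label{hilbert}
Let $Y\subset\Z$ be finite. Let $G=\sum_Yc_aI_a$, or $G=\sum_{Y\times Y}c_{ab}I_aI_b$ with $c_{ab}=c_{ba}$, and let $q$ be its degree. Assume that all coefficients are at most $D$ in modulus. Assume also that $|c_a-c_{a'}|$, respectively $|c_{ab}-c_{a'b}|$ for $b\ne a,a'$, is at most $D/\min(\ja a,\ja{a'})$. Then $G(I)=\hat G(\sum_YI_a,I)$, where $\hat G$ is a form of degree $q$ with
\[
|\hat G(X,I)|\le CD(|X|+|I|)^q .
\]
\end{lemma}
\begin{proof}
We may assume that $Y$ has at least two elements. Let $p,p'$ be two of largest modulus, with $|p|\ge|p'|$. For $q=1$ take $\hat G=c_pX+\sum(c_a-c_p)I_a$.

For $q=2$ put $u=u_p=c_{pp'}$, and $u_b=c_{pb}$ for $b\ne p$. Then $|u_b-u|\le D/\ja b$, and $|c_{ab}-u_b|\le D/\ja a$ for $a\ne b$. So the symmetric matrix $e_{ab}=c_{ab}-u_a-u_b+u$ satisfies
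\[
|e_{aa}|\le4D,\qquad|e_{ab}|\le\frac{2D}{\max(\ja a,\ja b)}\quad(a\ne b).
\]
Schur's test with the sequence $\ja a^{-1/2}$ shows that its operator norm is at most $CD$. Take
\[
\hat G=uX^2+2X\sum_a(u_a-u)I_a+\sum_{a,b}e_{ab}I_aI_b.\qedhere
\]
\end{proof}

\end{document}
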